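\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\p}{\partial}
\newcommand{\pb}{\bar\partial}
\newcommand{\e}{\epsilon}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title[Toda systems with variable coefficients]{Local masses of solutions to general Toda systems with variable coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a Toda system with constant coefficients, the total mass of an entire solution and the local mass of a blowup sequence are given by the Weyl group. We determine the simple Lie algebras for which this formula persists with variable coefficients. It holds for all singular sources exactly for $A_1$ and $A_2$. Without singular sources it holds exactly for $A_1,\dots,A_6,B_2,B_3,C_3,D_4$ and $G_2$. In all other cases it fails, even for coefficients tending to $1$ in $C^\infty$.

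For every simple Lie algebra we prove that the formula holds modulo the coroot lattice. This gives the a priori bound for the mean field Toda system on compact surfaces, including types $E_6,E_7,E_8$. The positive results use an almost flat connection and the $W$-invariants of degrees two and three. The counterexamples come from collapsing solutions of Bethe type equations.
\end{abstract}

\maketitle

\section{Introduction}

Fix a complex simple Lie algebra $\fg$ of rank $n$, with Cartan matrix $(a_{ij})$. We study sequences of solutions $u^k=(u^k_1,\dots,u^k_n)$ of
\begin{equation}\label{toda}
\Delta u_i^k+4\sum_{j=1}^n a_{ij}h_j^ke^{u_j^k}=4\pi\gamma_i\delta_0\quad\text{in }B_1\subset\C,\qquad \gamma_i>-1.
\end{equation}
The functions $u_i^k$ are $C^2$ in the punctured disk, and $u_i^k-2\gamma_i\log|z|$ is continuous on $\overline B_1$. We call the sequence \emph{admissible} if
\begin{equation}\label{adm}
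C^{-1}\le h_i^k\le C,\qquad \int_{B_1}h_i^ke^{u_i^k}\,dx\le C,\qquad \operatorname*{osc}_{\p B_1}u_i^k\le C,
\end{equation}
and \emph{of class $C^l$} if the $h_i^k$ are bounded in $C^l(\overline B_1)$. For $\fg=A_1$, \eqref{toda} is the equation of prescribed Gaussian curvature with one conical point.

Our aim is to compute the local masses, defined along a subsequence by
\[
\sigma_i=\lim_{r\to0}\lim_{k\to\infty}\frac4{2\pi}\int_{B_r}h_i^ke^{u_i^k}\,dx .
\]
They govern the compactness of the mean field system on a closed connected surface $(M,g)$,
\begin{equation}\label{mean}
\Delta_gu_i+\sum_{j=1}^na_{ij}\rho_j\Big(\frac{h_je^{u_j}}{\int_Mh_je^{u_j}}-\frac1{|M|}\Big)=4\pi\sum_{t=1}^N\gamma_{it}\Big(\delta_{p_t}-\frac1{|M|}\Big).
\end{equation}
In local coordinates \eqref{mean} takes the form \eqref{toda}, in general with nonconstant coefficients even when the $h_j$ in \eqref{mean} are constant.

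Let $\alpha_i$, $\alpha_i^\vee$ and $\omega_i$ be the simple roots, simple coroots and fundamental weights, with $a_{ij}=\alpha_i(\alpha_j^\vee)$. Let $W$ be the Weyl group and $Q^\vee=\bigoplus\Z\alpha_i^\vee$. Define $\mu,\beta,\lambda$ in the real Cartan subalgebra $\fh_0$ by
\[
\alpha_i(\mu)=1+\gamma_i,\qquad \beta=\sum_i\beta_i\alpha_i^\vee,\quad\beta_i=\tfrac12\sigma_i,\qquad \lambda=\mu-\beta .
\]
We say that the \emph{Weyl formula} holds if $\lambda\in W\mu$, that is, if
\begin{equation}\label{weyl}
\sigma_i=2\langle\omega_i-w\omega_i,\mu\rangle\quad(1\le i\le n)\qquad\text{for some }w\in W.
\end{equation}

Karmakar, Lin, Nie and Wei \cite{KLNW} showed that the total masses of a finite mass solution on $\R^2$ with $h_i=1$ are given by \eqref{weyl}, with $w$ the longest element. This is the Weyl formula for the sequence of dilates of one solution. Nie realized every $w\in W$ \cite{N1}, and recently proved \eqref{weyl} for all admissible sequences with $h_i^k=1$ that blow up only at the origin \cite{N2}. The extension to variable coefficients is left open there.

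For variable coefficients, the regular $A_2$ system was treated in \cite{JLW}, and singular systems of rank two in \cite{LWZ,LWYZ}. Lin, Yang and Zhong \cite{LYZ} proved \eqref{weyl} up to even integers for $A_n,B_n,C_n,G_2$ and sequences of class $C^3$, and deduced a priori bounds for \eqref{mean}. For types $D_n$ and $F_4$ see \cite{KLN,DF}. We know of no such result for $E_6,E_7,E_8$. Even for $A_2$ with a singular source, the integer terms had been removed only under arithmetic conditions on $\gamma$; see \cite{LWYZ} and the recent work \cite{LLWYZ}.

Our main theorem decides when the integer terms can be removed.

\begin{theorem}\label{main}
Consider admissible sequences of class $C^2$.
\begin{enumerate}
\item[(i)] The Weyl formula holds for all $\gamma_i>-1$ and all such sequences if and only if $\fg$ is $A_1$ or $A_2$.
\item[(ii)] It holds for all such sequences with $\gamma_1=\dots=\gamma_n=0$ if and only if $\fg$ is one of
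\begin{equation}\label{list}
A_1,\ A_2,\ A_3,\ A_4,\ A_5,\ A_6,\ B_2=C_2,\ B_3,\ C_3,\ D_4,\ G_2 .
\end{equation}
\end{enumerate}
In each remaining case of (i) and (ii), the formula fails for a sequence such that $h_i^k\to1$ in $C^\infty(\overline B_1)$ and $u_i^k\to-\infty$ locally uniformly on $\overline B_1\setminus\{0\}$.
\end{theorem}

For example, the regular $SU(8)$ system has the local mass $(2,4,12,18,12,4,2)$, which is not of the form \eqref{weyl}. The next theorem says what remains true in general. Here $|\cdot|$ is a $W$-invariant Euclidean norm on $\fh_0$.

\begin{theorem}\label{quant}
For every $\fg$ and every admissible sequence of class $C^1$,
\begin{equation}\label{cond}
\lambda\in W\mu+Q^\vee\qquad\text{and}\qquad|\lambda|=|\mu| .
\end{equation}
If $\fg=\mathfrak{sl}_{n+1}$ and the sequence is of class $C^2$, then also $\tr\lambda^3=\tr\mu^3$.
\end{theorem}

The equality $|\lambda|=|\mu|$ is the familiar Pohozaev identity \cite{LWZ}. The set $\mathcal B$ of those $\beta\in\sum\R_{\ge0}\alpha_i^\vee$ for which \eqref{cond} holds is finite. Let $\mathcal B_t$ be this set for the source strengths at $p_t$, and put
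\[
\Gamma_i=\Big\{4\pi\Big(l+\sum_{t=1}^N\langle\omega_i,\beta^{(t)}\rangle\Big):\ l\in\Z_{\ge0},\ \beta^{(t)}\in\mathcal B_t\Big\}.
\]
If all $\gamma_{it}$ are integers, then $\Gamma_i=4\pi\Z_{\ge0}$. Let $G$ be the Green function of $-\Delta_g$ with mean zero.

\begin{corollary}\label{apriori}
Let $\fg$ be any simple Lie algebra, let $h_i\in C^1(M)$ be positive, and let $\gamma_{it}>-1$. For $\rho$ in a compact subset of $\prod_i\big((0,\infty)\setminus\Gamma_i\big)$, all solutions of \eqref{mean} with mean zero satisfy
\[
\Big\|u_i+4\pi\sum_t\gamma_{it}G(\cdot,p_t)\Big\|_{L^\infty(M)}\le C .
\]
For $\fg=A_2$ and $h_i\in C^2(M)$, each $\mathcal B_t$ may be replaced by the six vectors $\mu-w\mu$ at $p_t$.
\end{corollary}

The last assertion removes the arithmetic hypotheses from the corresponding bounds in \cite{LWYZ,LLWYZ}.

With a singular source, the Weyl formula fails already for fixed coefficients. We call $(i,J)$ a \emph{star of order $m$} if $J$ is a set of neighbours of the node $i$ in the Dynkin diagram, $a_{ji}=-1$ for $j\in J$, and $m=1-\sum_{j\in J}a_{ij}$. Every $\fg\ne A_1,A_2$ has a star of order $3$ or $4$: use a multiple edge, or a node with two neighbours. For real $s$ we associate with a star the source strengths
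\begin{equation}\label{stargamma}
\gamma_i=s,\qquad\gamma_j=-\frac{ms}{m-1}\quad(j\in J),\qquad\gamma_l=0\quad\text{otherwise}.
\end{equation}

\begin{theorem}\label{fixed}
Let $(i,J)$ be a star of order $3$ or $4$. Let $h_1,\dots,h_n$ be smooth and positive on $\overline B_1$, and suppose that $\Delta\log h_i$ does not vanish to infinite order at $0$. For every small $s\neq0$ there is an admissible sequence with $h^k=h$ and sources \eqref{stargamma} such that
\[
\sigma_i=2m,\qquad\sigma_j=2\quad(j\in J),\qquad\sigma_l=0\quad\text{otherwise}.
\]
These masses violate the Weyl formula. For $\fg=A_2$, a star of order $2$ and any $0<\theta<1$, the same conclusion holds with suitable coefficients $h^k$ bounded in $C^{1,\theta}(\overline B_1)$.
\end{theorem}

A harmonic $\log h_i$ can be absorbed into $u_i$. So for $\fg\ne A_1,A_2$ and a common real analytic coefficient $h_i=h$, the theorem of \cite{N2} extends to all $\gamma$ if and only if $\log h$ is harmonic. For $A_2$, the class $C^2$ in Theorem \ref{main} cannot be lowered to any $C^{1,\theta}$ with $\theta<1$.

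\begin{remark}
If $\lambda=w(\mu-\nu)$ with $\nu\in Q^\vee$, then \eqref{cond} gives $2(\mu,\nu)=|\nu|^2$. Hence, for every $\fg$, the Weyl formula holds in class $C^1$ when $\mu$ avoids a locally finite union of hyperplanes. In the cases where the formula fails, we do not determine exactly which elements of $\mathcal B$ occur.
\end{remark}

All our examples come from polynomials. Write $\p=\p_z$. A tuple $y=(y_1,\dots,y_n)$ of monic polynomials is \emph{balanced} for $(h,\gamma)$ if its zeros lie in $B_1$ and are nonzero unless all $\gamma_i=0$, each $y_i$ has simple zeros, $y_i$ and $y_j$ have no common zero when $a_{ij}<0$, and
\begin{equation}\label{bethe}
F_i:=\p\log h_i+\frac{\gamma_i}z-\sum_{j\ne i}a_{ij}\frac{y_j'}{y_j}-\frac{y_i''}{y_i'}=0\quad\text{at every zero of }y_i .
\end{equation}
For $h=1$ these are the Bethe equations studied by Mukhin and Varchenko \cite{MV}.

\begin{theorem}\label{glue}
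Let $\gamma_i>-1$, let $h_i\in C^1(\overline B_1)$ be positive, and let $y$ be balanced for $(h,\gamma)$, with $h_i$ of class $C^2$ near the zeros of $y_i$. For small $\e>0$ there are solutions $u^\e$ of \eqref{toda} with coefficients $h$ such that, as $\e\to0$,
\[
\frac1\pi h_ie^{u_i^\e}\rightharpoonup\sum_{y_i(p)=0}\delta_p,\qquad
u_i^\e-2\log\e-2\gamma_i\log|z|\to-2\sum_ja_{ij}\log|y_j| .
\]
The first limit is in the sense of measures on $\overline B_1$. The second is locally uniform on $\overline B_1$ away from the zeros of $y$.
\end{theorem}

Several ideas are borrowed. The connection and the $W$-invariants are those of \cite{KLNW}. Comparing the $W$-invariants at the source and on a circle enclosing the local mass is the method of \cite{N2}; here they are not holomorphic, and we control the error in degrees two and three. For degree three we use a symmetrization familiar from vortex sheets \cite{Sch}. Theorem \ref{glue} is a gluing result in the tradition of \cite{BP,DKM}. Rings of bubbles, and their relation to $\Delta\log h$, are known for the singular Liouville equation \cite{KL,WZ}.

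In Section 2 we derive Theorem \ref{main} and Corollary \ref{apriori} from the later sections. Theorem \ref{quant} is proved in Section 3, and Theorem \ref{glue} in Section 4. Sections 5 and 6 construct balanced polynomials with and without a singular source. Appendix A contains a computation with small lattices.

\section{Proof of Theorem \ref{main}}

\subsection{Notations}
Let $E_0,\gamma\in\fh_0$ be given by $\alpha_i(E_0)=1$ and $\alpha_i(\gamma)=\gamma_i$, so that $\mu=E_0+\gamma$. No root vanishes on an element of $WE_0$, and $WE_0\subset E_0+Q^\vee$. We extend the inner product of $\fh_0$ bilinearly to its complexification $\fh$. With $c_i=\frac12|\alpha_i^\vee|^2$ we have $(X,\alpha_i^\vee)=c_i\alpha_i(X)$ for $X\in\fh$.

We use the inequality of Brezis and Merle \cite[Theorem 1]{BM} in the following form. If $D$ is a disk, $v=0$ on $\p D$ and $q\|\Delta v\|_{L^1(D)}\le2\pi$, then $\int_De^{q|v|}\le C(D)$.

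\subsection{Supplementary lemmas}

\begin{lemma}\label{lattice}
Let $\fg$ be in the list \eqref{list}. Suppose that $\lambda\in E_0+Q^\vee$ and $|\lambda|=|E_0|$, and in type $A$ also that $\tr\lambda^3=\tr E_0^3$. Then $\lambda\in WE_0$.
\end{lemma}

The proof is in Appendix A.

\begin{lemma}\label{collapse}
Let $y^k$ be balanced for $(h^ke^{H^k},\gamma)$. Here $\gamma_i>-1$, the $h_i^k$ are as in Theorem \ref{glue} with $C^{-1}\le h_i^k\le C$, and the $H_i^k$ are real harmonic polynomials of bounded degree with bounded coefficients. Suppose that $\deg y_i^k=\beta_i$ and that all zeros tend to $0$.

Then there is an admissible sequence with coefficients $h^k$ and masses $\sigma_i=2\beta_i$, which tends to $-\infty$ locally uniformly on $\overline B_1\setminus\{0\}$. If the $h^k$ are bounded in $C^\infty(\overline B_1)$, there is also such a sequence whose coefficients tend to $1$ in $C^\infty(\overline B_1)$.
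\end{lemma}

\begin{proof}
Apply Theorem \ref{glue} for each $k$, with $\e=\e_k$ sufficiently small, and add $H_i^k$ to the $i$th component. The two limits in that theorem give the first assertion.

For the second, put $\hat h^k=h^ke^{H^k}$. The tuple $\big(s_k^{-\beta_i}y_i^k(s_kz)\big)_i$ is balanced for the coefficients $\hat h_i^k(s_kz)/\hat h_i^k(0)$. If $s_k\to0$ slowly, its zeros still tend to $0$, and these coefficients tend to $1$ in $C^\infty$. Now apply the first assertion.
\end{proof}

\subsection{Proofs of Theorems}

\begin{proof}[Proof of Theorem \ref{main}]
For $A_1$, the equality $|\lambda|=|\mu|$ gives $\lambda=\pm\mu$. For $A_2$, Theorem \ref{quant} shows that the diagonal $3\times3$ matrices $\lambda$ and $\mu$ have the same first three power sums. So they differ by a permutation. If $\gamma=0$ and $\fg$ is in \eqref{list}, then Theorem \ref{quant} and Lemma \ref{lattice} give $\lambda\in WE_0$.

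If $\fg\ne A_1,A_2$, apply Proposition \ref{starprop} with $h_l=e^{|z|^2}$ for all $l$, and then Lemma \ref{collapse}. The resulting masses are those of Theorem \ref{fixed}, which violate \eqref{weyl}.

If $\fg$ is not in \eqref{list}, its Dynkin diagram contains $A_7$, $B_4$, $C_4$, $D_5$ or $F_4$. Proposition \ref{regprop} and Lemma \ref{collapse} then give a sequence with $\gamma=0$ for which a simple root vanishes on $\lambda$. Hence $\lambda\notin WE_0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{apriori}]
Take solutions $u^k$ with mean zero and $\rho^k\to\rho$, where $0<\rho_i\notin\Gamma_i$. Put
\[
Z_i^k=\int_Mh_ie^{u_i^k},\qquad m_i^k=\frac{\rho_i^kh_ie^{u_i^k}}{Z_i^k},\qquad v_i^k=u_i^k+4\pi\sum_t\gamma_{it}G(\cdot,p_t)=\sum_ja_{ij}\,G*m_j^k .
\]
Jensen's inequality gives $Z_i^k\ge c>0$. Along a subsequence, $m_i^k\rightharpoonup m_i$, and $u_i^k\to u_i$ in $L^1$ and almost everywhere.

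Near any point, choose a conformal coordinate. Subtract from $u_i^k$ the constant $\log Z_i^k$ and a smooth solution of $\Delta_gq_i=\text{const}$ that removes the constant terms of \eqref{mean}. This gives \eqref{toda}, with coefficients bounded in $C^1$. The proof of Theorem \ref{quant} uses the oscillation bound only through \eqref{green} below, and \eqref{green} holds here because $u^k$ is bounded in $L^1$. So the theorem applies, with $m_i(\{p\})=4\pi\beta_i$. Away from the $p_t$ it gives $\beta\in Q^\vee$. Hence the set $S$ of atoms of the $m_i$ is finite.

By the Brezis--Merle inequality, $e^{|v_i^k|}$ is bounded in $L^q_{loc}(M\setminus S)$ for every $q<\infty$. So $h_ie^{u_i^k}$ is bounded in $L^{q_0}_{loc}(M\setminus S)$ for some $q_0>1$. If $S$ is empty, elliptic estimates bound $v^k$ in $L^\infty$, as required.

Suppose that $p\in S$. At $p$ we have $\beta\neq0$ and
\[
0=|\mu|^2-|\lambda|^2=\sum_ic_i\beta_i\big(\alpha_i(\mu)+\alpha_i(\lambda)\big),
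\]
so $\alpha_i(\lambda)<0$ for some $i$. The mean $\bar u_i(r)$ of $u_i$ on circles about $p$ satisfies $r\bar u_i'(r)\to2\alpha_i(\lambda)-2<-2$ as $r\to0$. By Jensen's inequality $e^{u_i}$ is not integrable, and by Fatou's lemma $Z_i^k\to\infty$. Thus $m_i$ is supported on $S$, and $\rho_i=m_i(S)\in\Gamma_i$. This is a contradiction.

For $A_2$ and $h_i\in C^2$, Theorem \ref{quant} gives $\lambda\in W\mu$ at each point, which proves the last assertion.
\end{proof}

\section{Holonomy and $W$-invariants}

In this section we prove Theorem \ref{quant}.

\subsection{The two ends}
Put $\nu_i=h_ie^{u_i}$ and $f_i=\log h_i$, and let $\phi$ be the $\fh$-valued function with $\alpha_i(\phi)=\p u_i$. We often omit the index $k$. Away from the origin,
\begin{equation}\label{first}
\pb\phi=-\sum_i\nu_i\alpha_i^\vee,\qquad\p\nu_i=\big(\alpha_i(\phi)+\p f_i\big)\nu_i .
\end{equation}
Green's formula and \eqref{adm} give, uniformly in $k$ and $z\in B_{1/2}$,
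\begin{equation}\label{green}
\phi(z)=\frac\gamma z-\frac1\pi\sum_i\alpha_i^\vee\int_{B_1}\frac{\nu_i(\zeta)}{z-\zeta}\,dx_\zeta+O(1).
\end{equation}

Choose $r_k\to0$ so slowly that $\int_{B_{Rr_k}}\nu_i^k\to\pi\beta_i$ for every $R>0$. From now on, replace $u^k$ by $u^k(r_kz)+2\log r_k$ and $h^k$ by $h^k(r_kz)$. Then $\nu_i^k\rightharpoonup\pi\beta_i\delta_0$ on $\C$, with bounded total mass. The rescaled form of \eqref{green} gives $\phi^k\to(\gamma-\beta)/z$ in $L^1_{loc}$. Moreover $\|\nabla f^k\|_{C^0}\to0$, and in class $C^2$ also $\|\nabla f^k\|_{C^1}\to0$.

For fixed $k$ and $s\to0$, the same formula gives $s\phi^k(sz)\to\gamma/z$ in $L^1_{loc}$, and $s^2\nu_i^k(sz)\to0$ in $L^1_{loc}$. The next lemma therefore applies both to the sequence, with $\xi=\gamma-\beta$, and to the rescalings of one solution, with $\xi=\gamma$.

\begin{lemma}\label{neck}
Consider solutions on domains exhausting $\C^*=\C\setminus\{0\}$, with $C^{-1}\le h_i\le C$. Suppose that $\nu_i\to0$ and $\phi\to\xi/z$ in $L^1_{loc}(\C^*)$. Then $\nu_i\to0$ locally uniformly, and $\phi\to\xi/z$ in $W^{1,q}_{loc}(\C^*)$ for every $q<\infty$.
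\end{lemma}

\begin{proof}
On a disk $D\Subset\C^*$ write $u_i=v+g$, with $g$ harmonic and $v=0$ on $\p D$. Since $\Delta v\to0$ in $L^1$, we have $v\to0$ in $W^{1,1}$, and $e^{|v|}$ is eventually bounded in each $L^q$. Then $\nabla g$ is bounded in $L^1(D)$, so $g$ has bounded oscillation on any disk $D'\Subset D$. By Jensen's inequality the mean of $u_i$ on $D'$ tends to $-\infty$. Hence $g\to-\infty$ uniformly on $D'$, and $\nu_i\to0$ in $L^q(D')$.

Interior estimates for $\pb$ now give the convergence of $\phi$. In particular $u_i$ has locally bounded oscillation, so $\nu_i\to0$ locally uniformly.
\end{proof}

\subsection{The holonomy}
Choose root vectors with $[e_{\alpha_i},e_{-\alpha_j}]=\delta_{ij}\alpha_i^\vee$. Let ${}^*$ be the conjugate linear anti-involution of $\fg$ that fixes $\fh_0$ and exchanges $e_{\pm\alpha_i}$. Let $K$ be the compact simply connected group with Lie algebra $\{X:X^*=-X\}$. The form
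\[
\omega=A\,dz-A^*d\bar z,\qquad A=-\tfrac12\phi+\sum_i\sqrt{\nu_i}\,e_{-\alpha_i},
\]
is a $C^1$ connection with group $K$ away from the origin. By \eqref{first}, its curvature is
\[
R=d\omega+\tfrac12[\omega,\omega]=-\tfrac12\sum_i\sqrt{\nu_i}\,\big(\pb f_i\,e_{-\alpha_i}+\p f_i\,e_{\alpha_i}\big)\,dz\wedge d\bar z .
\]
The Cauchy--Schwarz inequality gives $\|R\|_{L^1(B_1)}\le C\|\nabla f^k\|_{C^0}\to0$.

In polar coordinates solve $\p_\vartheta g=g\omega_\vartheta$ with $g(r,0)=1$, and put $T(r)=g(r,2\pi)$. Then $\p_\vartheta(\p_rg\,g^{-1}-g\omega_rg^{-1})=gR_{r\vartheta}g^{-1}$, and hence
\[
T'T^{-1}=T\omega_r(r,0)T^{-1}-\omega_r(r,0)+\int_0^{2\pi}gR_{r\vartheta}g^{-1}\,d\vartheta .
\]
The first two terms together are tangent to the conjugacy class of $T$. So every character $\Theta$ of $K$ satisfies
\[
|\Theta(T(1))-\Theta(T(s))|\le C_\Theta\|R\|_{L^1(B_1)}\qquad(0<s<1).
\]

In the setting of Lemma \ref{neck}, $\omega\to-\ii\,\xi\,d\vartheta$ uniformly on the unit circle. Let $s\to0$ and then $k\to\infty$. We find that $\exp(-2\pi\ii\,\gamma)$ and $\exp(-2\pi\ii(\gamma-\beta))$ are conjugate in $K$. Conjugate elements of a maximal torus are conjugate under $W$. Since $K$ is simply connected, the kernel of $X\mapsto\exp(2\pi\ii X)$ on $\fh_0$ is $Q^\vee$. Thus $\gamma-\beta\in W\gamma+Q^\vee$. Adding $E_0$ gives $\lambda\in W\mu+Q^\vee$.

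\subsection{The invariants of degrees two and three}
Give $\p^l\phi$ the weight $l+1$. Let $S(\phi)$ be a differential polynomial of weight $d\in\{2,3\}$. For constant $\xi$ we have $S(\xi/z)=\hat S(\xi)z^{-d}$, with $\hat S$ a polynomial.

Fix $\chi\in C_c^\infty(B_2)$ with $\chi=1$ on $B_1$, and put $\chi_s(z)=\chi(z/s)$. The integral $-\frac1\pi\int z^{d-1}S(\phi)\,\pb\chi_s$ equals $\hat S(\xi)$ when $\phi=\xi/z$. It is compatible with rescaling. It is also continuous under the convergence in Lemma \ref{neck}, since $\p^2\phi$ occurs only linearly and can be integrated by parts. Therefore
\begin{equation}\label{flux}
\hat S(\gamma-\beta)-\hat S(\gamma)=\lim_{k\to\infty}\lim_{s\to0}\frac1\pi\int g_s\,\pb S(\phi^k)\,dx,\qquad g_s=z^{d-1}(\chi-\chi_s).
\end{equation}

First take $S=\frac12(\phi,\phi)-(E_0,\p\phi)$. By \eqref{first}, $\pb S=\sum_ic_i\nu_i\,\p f_i$, so the right side of \eqref{flux} is zero. Since $2\hat S(\xi)=|\xi+E_0|^2-|E_0|^2$, we get $|\lambda|=|\mu|$. This proves \eqref{cond}.

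Now let $\fg=\mathfrak{sl}_{n+1}$ with $n\ge2$, and let the sequence be of class $C^2$. (For $n=1$ both cubic traces vanish.) Write $\phi=\operatorname{diag}(\phi_0,\dots,\phi_n)$. Then $\alpha_i(\phi)=\phi_{i-1}-\phi_i$ and $\pb\phi_j=\nu_j-\nu_{j+1}$, where $\nu_0=\nu_{n+1}=0$. Let $S$ be the coefficient of $\p^{n-2}$ in
\[
\mathcal D=(\p+\phi_n)\cdots(\p+\phi_0).
\]
For $\phi=\xi/z$ we have $\mathcal Dz^b=\prod_j\big(b-\frac n2+(\xi+E_0)_j\big)z^{b-n-1}$. Hence $\hat S(\xi)$ is $\frac13\tr(\xi+E_0)^3$ plus a function of $|\xi+E_0|$. It remains to show that the right side of \eqref{flux} is zero.

Put $m_i=\nu_i\,\p f_i$. As operators, $\nu_i(\p+\phi_{i-1})-(\p+\phi_i)\circ\nu_i=-m_i$ by \eqref{first}. Differentiating the coefficients of $\mathcal D$ gives
\[
\pb\mathcal D=-\sum_i(\p+\phi_n)\cdots(\p+\phi_{i+1})\circ m_i\circ(\p+\phi_{i-2})\cdots(\p+\phi_0).
\]
Since $\tr\phi=0$, it follows that
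\[
\pb S=\sum_i\big[-(n-i)\,\p m_i+m_i(\phi_{i-1}+\phi_i)\big].
\]
Define $b_0=0$ and $b_{i-1}-b_i=\p f_i$, so that $\|b\|_{C^1}\to0$. We use the identity
\[
(b_{i-1}-b_i)(\phi_{i-1}+\phi_i)=2(b_{i-1}\phi_{i-1}-b_i\phi_i)-(b_{i-1}+b_i)(\phi_{i-1}-\phi_i).
\]
Together with \eqref{first}, it gives
\[
\pb S=-\sum_i(n-i)\,\p m_i-\sum_i(b_{i-1}+b_i)(\p\nu_i-m_i)-2\sum_jb_j\phi_j\,\pb\phi_j .
\]
The functions $g_s$ are bounded in $C^1$, uniformly in $s$. After integration by parts, the first two sums contribute $o(1)$ to \eqref{flux}.

For the last sum put $\tau=\nu_j-\nu_{j+1}$ and $\psi=g_sb_j$. By \eqref{green}, on $B_2$ we have
\[
\phi_j(z)=\frac1\pi\int_{B_3}\frac{\tau(\zeta)}{z-\zeta}\,dx_\zeta+O(|z|^{-1}).
\]
The error term contributes $o(1)$, because $|g_s|\le C|z|^2$. The main term contributes a multiple of
\[
\iint_{B_3\times B_3}\frac{\psi(z)}{z-\zeta}\,\tau(z)\tau(\zeta)=\frac12\iint_{B_3\times B_3}\frac{\psi(z)-\psi(\zeta)}{z-\zeta}\,\tau(z)\tau(\zeta).
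\]
These integrals converge absolutely, since $\tau$ is integrable and is bounded on the support of $\psi$. The right side is at most $C\|b\|_{C^1}\|\tau\|_{L^1}^2=o(1)$, uniformly in $s$. This completes the proof of Theorem \ref{quant}.\qed

\section{Local solutions from balanced polynomials}

In this section we prove Theorem \ref{glue}.

\subsection{The ansatz}
We may assume that every $y_j$ has a zero. Indeed, if $y_j=1$, choose a new point $p\notin\overline B_1$, replace $y_j$ by $z-p$, and multiply each $h_i$ by $|z-p|^{2a_{ij}}$ on $\overline B_1$. This preserves \eqref{bethe}. The factor can be absorbed into $u_i$ at the end, since its logarithm is harmonic on $\overline B_1$. Extend the $h_i$ to positive continuous functions on $\C$ that are smooth near the new points and satisfy \eqref{bethe} there.

Let $Z$ be the disjoint union of the zero sets of the $y_i$, and let $i(p)$ be the index of $p\in Z$. Put $a_{pp'}=a_{i(p)i(p')}$. Given $p\in Z$, we write $i=i(p)$. A primed sum or product runs over the other elements $p'\in Z$ with $a_{pp'}\ne0$; as points of the plane, these differ from $p$. Condition \eqref{bethe} says that
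\[
K_p(z)=h_i(z)|z|^{2\gamma_i}{\prod}'|z-p'|^{-2a_{pp'}}
\]
has a critical point at $p$. Put
\[
\e_p=\e K_p(p)^{1/2},\qquad\zeta_p=\frac{z-p}{\e_p},\qquad L_p=\log(\e_p^2+|z-p|^2).
\]
The coordinate $\zeta_p$ identifies $\C\cup\{\infty\}$ with the unit sphere $S^2$. Its area form is $dS_p=4\e_p^2e^{-2L_p}dx=\Delta L_p\,dx$.

Choose $\chi_p\in C_c^\infty(\C)$ with $0\le\chi_p\le1$, equal to $1$ near $p$ and to $0$ near the other zeros of $y_i$, such that $\sum_{i(p)=i}\chi_p=1$ on $\overline B_1$. Fix $1<q<2$ with $q\gamma_i>-1$ for all $i$. Then $W^{2,q}(S^2)\subset C^{0,\theta}(S^2)$ with $\theta=2-2/q$.

The unknown is $X=(\psi_p,\tau_p,\eta_p)_{p\in Z}$. Here $\psi_p\in W^{2,q}(S^2)$ is orthogonal to the three coordinate functions, $\tau_p\in\R$ and $\eta_p\in\R^2$. We write $\|X\|$ for the product norm. Set $w_p=\psi_p(\zeta_p)-\tau_pL_p$ and
\[
u_i=2\log\e+2\gamma_i\log|z|+\sum_{p\in Z}a_{i\,i(p)}(w_p-L_p)+P_i .
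\]
The function $P_i$ is a real harmonic polynomial of fixed degree. It depends linearly on $X$ and is obtained by Hermite interpolation from the following data at the zeros $p$ of $y_i$:
\[
P_i(p)=2\tau_p\log\e_p^2-{\sum}'a_{pp'}w_{p'}(p),\qquad\nabla P_i(p)=\eta_p/\e_p .
\]
Its coefficients are $O(\|X\|/\e)$.

The function $u$ solves \eqref{toda} in $B_1$ provided that $-\Delta(w_p-L_p)=4\chi_ph_ie^{u_i}$ on $\C$ for every $p$. After division by the density of $dS_p$, this equation reads
\begin{equation}\label{sphere}
1+\tau_p-\Delta_{S^2}\psi_p=\Omega_p\,e^{\ell_p(X)},
\end{equation}
where
\begin{align*}
\Omega_p&=\chi_p\,K_p(p)^{-1}h_i|z|^{2\gamma_i}{\prod}'e^{-a_{pp'}L_{p'}},\\
\ell_p(X)&=2\psi_p-2\tau_p\log(1+|\zeta_p|^2)+{\sum}'a_{pp'}\big(w_{p'}-w_{p'}(p)\big)+P_i-P_i(p).
\end{align*}
The principal part of the linear map $\ell_p$ is
\[
\ell_p^0(X)=2\psi_p-2\tau_p\log(1+|\zeta_p|^2)+\eta_p\cdot\zeta_p .
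\]

\subsection{Estimates}
Put $d=|z-p|$, and let $\|\cdot\|_q$ be the norm of $L^q(dS_p)$. Since $\nabla K_p(p)=0$, we have $|\Omega_p-1|\le C(\e^2+d^2)$ for $d\le d_0$, where $d_0>0$ is small and fixed. For $d\ge d_0$, the function $\Omega_p$ has compact support and is at most $C|z|^{2\gamma_i}$. Also $dS_p\le C\e^2(\e^2+d^2)^{-2}dx$. Since $1<q<2$ and $\theta q<2$, direct integration gives
\begin{equation}\label{est1}
\begin{gathered}
\|\Omega_p-1\|_q+\|\Omega_pd^2\|_q\le C\e^{2/q},\qquad\|\Omega_pd^\theta\|_q\le C\e^\theta,\\
\|(\Omega_p-1)(1+|\zeta_p|)\|_q\le C\e^{2/q-1}.
\end{gathered}
\end{equation}

On $\C$ we have $|\ell_p^0(X)|\le C(1+|\zeta_p|)\|X\|$, and $|\zeta_p|\in L^q(S^2)$ because $q<2$. On the support of $\chi_p$ we have
\begin{equation}\label{est2}
|\ell_p(X)|\le\frac C\e\|X\|,\qquad|\ell_p(X)-\ell_p^0(X)|\le C\Big(d^\theta|\log\e|+\frac{d^2}\e\Big)\|X\| .
\end{equation}
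For the second bound, the H\"older continuity of $\psi_{p'}$ and the form of $L_{p'}$ give $|w_{p'}-w_{p'}(p)|\le Cd^\theta|\log\e|\,\|X\|$. Taylor's formula gives $|P_i-P_i(p)-\eta_p\cdot\zeta_p|\le Cd^2\|X\|/\e$. Combining \eqref{est1} and \eqref{est2}, we obtain
\begin{equation}\label{est3}
\|\Omega_p\ell_p(X)-\ell_p^0(X)\|_q\le o(1)\|X\|,\qquad\|\Omega_p\ell_p(X)\|_q\le C\|X\| .
\end{equation}

\subsection{The fixed point}
Equation \eqref{sphere} is $\mathcal L_pX=\mathcal N_p(X)$, with
\begin{align*}
\mathcal L_pX&=-(\Delta_{S^2}+2)\psi_p+\tau_p\big(1+2\log(1+|\zeta_p|^2)\big)-\eta_p\cdot\zeta_p,\\
\mathcal N_p(X)&=\Omega_pe^{\ell_p(X)}-1-\ell_p^0(X).
\end{align*}
The operator $\mathcal L=(\mathcal L_p)$ does not depend on $\e$. The kernel and cokernel of $\Delta_{S^2}+2$ are spanned by the coordinate functions
\[
\frac{2\re\zeta}{1+|\zeta|^2},\qquad\frac{2\operatorname{Im}\zeta}{1+|\zeta|^2},\qquad\frac{|\zeta|^2-1}{|\zeta|^2+1}.
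\]
Their pairings with $\re\zeta$, $\operatorname{Im}\zeta$ and $1+2\log(1+|\zeta|^2)$ form a diagonal matrix with positive diagonal entries. Hence $\mathcal L$ is an isomorphism onto $L^q(S^2)^Z$.

By \eqref{est1}, $\|\mathcal N_p(0)\|_q\le C\e^{2/q}$. Fix a large constant $C_1$. On the ball $\|X\|\le C_1\e^{2/q}$, \eqref{est2} shows that $\ell_p(X)\to0$ uniformly on the support of $\chi_p$. So by \eqref{est3} the derivative
\[
d\mathcal N_p(X)Y=\big(e^{\ell_p(X)}-1\big)\Omega_p\ell_p(Y)+\Omega_p\ell_p(Y)-\ell_p^0(Y)
\]
has norm $o(1)$ on this ball. For small $\e$, the map $\mathcal L^{-1}\mathcal N$ is therefore a contraction of the ball. Its fixed point gives a solution of \eqref{toda}, which is classical away from $0$ by elliptic regularity.

Since $2/q>1$, both $P_i$ and $w_p$ tend to $0$ uniformly on compact sets. Finally, $4\chi_ph_ie^{u_i}dx=\Omega_pe^{\ell_p}dS_p\rightharpoonup4\pi\delta_p$. This proves Theorem \ref{glue}.\qed

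\section{Rings of zeros near a singular source}

We place a small ring of $m$ zeros around a point $r$ close to the source. A harmonic factor with bounded coefficients can adjust all the equations \eqref{bethe} except one. That one is solved by using $\Delta\log h_i$, and this determines the radius of the ring.

\begin{lemma}\label{ring}
Let $m\in\{3,4\}$ and $s\in\R\setminus\Z$. Let $f$ be a smooth real function near $0$ such that $\Delta f$ does not vanish to infinite order at $0$. Along a sequence $r\to0$ in $\C^*$, there are distinct points $p_1,\dots,p_m$ with $0<|p_l-r|\le C|r|^2$, and real harmonic polynomials $H$ of bounded degree with bounded coefficients, such that
\begin{equation}\label{ringeq}
\p(f+H)(p_l)+\frac s{p_l}+\frac{m-1}{p_l-r}-\sum_{l'\ne l}\frac2{p_l-p_{l'}}=0\qquad(1\le l\le m).
\end{equation}
The same holds for $m=2$ and $f=|z-r|^{1+\theta}$, where $0<\theta<1$.
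\end{lemma}

\begin{proof}
Let $m\in\{3,4\}$. After subtracting a fixed harmonic polynomial, the Taylor series of $f$ begins with a homogeneous polynomial $f_0$ such that $\Delta f_0\not\equiv0$. Let $r\to0$ along a ray on which $\Delta f_0\ne0$, and put $K=f_{z\bar z}(r)$. Then
\[
|\nabla^2f|\le C|K|,\qquad|\nabla^3f|\le C|K|/|r|\qquad\text{on }B_{|r|/2}(r).
\]
Take $H$ linear with $\p H=-\p f(r)$. Define $\delta>0$ by $\delta^{m-2}=|K||r|^m$, so that $\delta\le C|r|^2$.

We look for $p_l=r+qX_l$. Here $q=\delta Q$, with $Q$ in an annulus $C_2^{-1}\le|Q|\le C_2$ to be fixed below. The $X_l$ are the roots of
\[
y(X)=X^m-1+\sum_{j=1}^{m-1}b_jX^j,\qquad b=(b_j)\text{ small},
\]
and so they are close to the $m$th roots of unity $\xi_l$. Put $t=q/r$, which tends to $0$, and
\[
\varphi(X)=q\big(\p f(r+qX)-\p f(r)\big)=K|q|^2\bar X+f_{zz}(r)q^2X+o(|K|\delta^2).
\]
After multiplication by $q$, \eqref{ringeq} is the case $\Lambda=0$ of
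\begin{equation}\label{mult}
\frac{m-1}{X_l}-\frac{y''(X_l)}{y'(X_l)}+\frac{st}{1+tX_l}+\varphi(X_l)-\frac\Lambda{X_l}=0\qquad(1\le l\le m).
\end{equation}

We first solve \eqref{mult} for $(b,\Lambda)\in\C^m$. Omit the third and fourth terms. What remains vanishes at $(b,\Lambda)=0$, and its differential there is
\[
(b,\Lambda)\mapsto\Big(\frac1m\sum_{j=1}^{m-1}j(m-j)b_j\xi_l^{j-1}-\Lambda\xi_l^{m-1}\Big)_l .
\]
This map is invertible. The omitted terms depend continuously on $Q$ and tend to $0$ in $C^1$, uniformly in $Q$. So for small $r$ there is a unique small solution $(b,\Lambda)$. It is continuous in $Q$ and tends to $0$ uniformly.

Next we compute $\Lambda$. Let $T(X)=X^{m-1}(1+tX)^s$. By \eqref{mult}, the residue of $T/y^2$ at $X_l$ is
\[
\frac{T}{y'^2}\Big(\frac{T'}T-\frac{y''}{y'}\Big)\Big|_{X_l}=\Big(\frac{\xi_l}{m^2}+o(1)\Big)\Big(\frac\Lambda{X_l}-\varphi(X_l)\Big).
\]
The sum of these residues is also the integral of $T/(2\pi\ii\,y^2)$ over $|X|=2$. Expand $T$ in powers of $t$. The terms of order less than $m$ contribute nothing, because their integrands are $O(X^{-2})$ at infinity. So the sum is $\binom smt^m(1+o(1))$. Since $\sum_l\xi_l^2=0$, we obtain
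\[
(1+o(1))\frac{\Lambda}{|K|\delta^2}=m\binom sm\frac{|r|^m}{r^m}\,Q^m+\frac K{|K|}\,|Q|^2+o(1).
\]
Here $\binom sm\ne0$ and $m>2$. Fix $C_2$ large. For small $r$, the winding number of $\Lambda$ is then $m$ on $|Q|=C_2$ and $0$ on $|Q|=C_2^{-1}$. Hence $\Lambda$ vanishes somewhere in the annulus, and this gives \eqref{ringeq}.

For $m=2$ take $H=0$ and $\delta=|r|^{2/(1-\theta)}$. Now $\varphi(X)=\frac{1+\theta}2|q|^{1+\theta}|X|^{\theta-1}\bar X$, and the same computation gives
\[
(1+o(1))\frac\Lambda{\delta^{1+\theta}}=2\binom s2\frac{|r|^2}{r^2}\,Q^2+\frac{1+\theta}2\,|Q|^{1+\theta}+o(1).
\]
We conclude as before.
\end{proof}

\begin{proposition}\label{starprop}
Let the star and the coefficients $h$ be as in Theorem \ref{fixed}. For $m=2$ take $h_i=\exp|z-r|^{1+\theta}$, and let the other coefficient be $1$. Let $\gamma$ be given by \eqref{stargamma} with $s\notin\Z$; the condition $\gamma_l>-1$ is not needed here. Then, along a sequence $r\to0$, the tuple
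\[
y_i=\prod_{l=1}^m(z-p_l),\qquad y_j=z-r\quad(j\in J),\qquad y_l=1\quad\text{otherwise}
\]
is balanced for $(he^H,\gamma)$. The $H_l$ are real harmonic polynomials of bounded degree with bounded coefficients.
\end{proposition}

\begin{proof}
Apply Lemma \ref{ring} with $f=\log h_i$. Then \eqref{ringeq} is \eqref{bethe} for $y_i$. The Dynkin diagram is a tree, so no two nodes of $J$ are adjacent, and the $y_j$ may share the zero $r$.

Sum \eqref{ringeq} over $l$. The double sum cancels, and $|p_l-r|\le C|r|^2$ gives $\sum_ls/p_l=ms/r+O(1)$. Hence
\[
\frac{\gamma_j}r+\sum_l\frac1{r-p_l}=-\frac1{m-1}\Big(\frac{ms}r+\sum_l\frac{m-1}{p_l-r}\Big)=O(1)\qquad(j\in J).
\]
So \eqref{bethe} for $y_j$ holds with a linear $H_j$ whose coefficients are bounded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fixed}]
For small $s\ne0$ all $\gamma_l$ exceed $-1$. Proposition \ref{starprop} and Lemma \ref{collapse} give the required sequence, with $\beta=m\alpha_i^\vee+\sum_{j\in J}\alpha_j^\vee$.

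Let $w=s_i\prod_{j\in J}s_j$, where the $s_l$ are the simple reflections. Then $\beta=E_0-wE_0$, so $\lambda=wE_0+\gamma$. If $\lambda=w'\mu$, then $|w'E_0-wE_0|\le2|\gamma|$, which forces $w'=w$ for small $s$. But for $j\in J$ the coefficient of $\alpha_j^\vee$ in $\mu-w\mu$ is $1+\gamma_j$, whereas $\beta_j=1$. Hence $\lambda\notin W\mu$.
\end{proof}

\section{The case without singular sources}

We pull back the tuple of Proposition \ref{starprop} by $z\mapsto z^3$. We then replace the singular source by a cluster of simple zeros.

In the table below, the nodes of $A_7,B_4,C_4,F_4$ are numbered along the chain, with $a_{34}=-2$ for $B_4$, $a_{43}=-2$ for $C_4$ and $a_{23}=-2$ for $F_4$. In $D_5$ the chain is $1,2,3$, and nodes $4,5$ are joined to $3$.
\[
\begin{array}{c|c|c|c|l|l}
 & i & J & J' & (N_l) & (\beta_l)\\ \hline
A_7&4&\{3,5\}&\{3,5\}&(1,2,0,0,0,2,1)&(1,2,6,9,6,2,1)\\
B_4&3&\{4\}&\{2,4\}&(2,1,2,0)&(2,4,11,6)\\
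C_4&4&\{3\}&\{3\}&(1,2,0,0)&(1,2,6,9)\\
D_5&3&\{4,5\}&\{2,4,5\}&(2,1,2,0,0)&(2,4,11,6,6)\\
F_4&2&\{3\}&\{3\}&(2,1,0,1)&(2,10,6,1)
\end{array}
\]
If $\fg$ contains one of these diagrams, put $N_l=\beta_l=0$ at its other nodes. Let $M_l=N_l+3$ for $l\in J'$ and $M_l=N_l$ otherwise. In every row the following hold by inspection.
\begin{enumerate}
\item[(a)] $(i,J)$ is a star of order $3$, $J\subset J'$, $i\notin J'$, and no two nodes of $J'$ are adjacent.
\item[(b)] For $j\in J'$ we have $N_j\le1$ and $-\sum_la_{jl}N_l=2$. Hence $-\sum_la_{jl}M_l=-4$.
\item[(c)] $-\sum_la_{il}M_l=6$.
\item[(d)] Adjacent nodes never have the same nonzero value of $N$. If $N_l=2$, then $-\sum_{l':N_{l'}=1}a_{ll'}=1$.
\item[(e)] $\beta_i=M_i+9$, $\beta_j=M_j+3$ for $j\in J$, and $\beta_l=M_l$ otherwise.
\end{enumerate}

\begin{proposition}\label{regprop}
Suppose that the diagram of $\fg$ contains one of the five diagrams above. There are tuples $y^k$, balanced for $(h^k,0)$, such that $\deg y_l^k=\beta_l$, the zeros tend to $0$, and the $\log h_l^k$ are bounded in $C^\infty(\overline B_1)$. Moreover $\alpha_j(E_0-\beta)=0$ for $j\in J$.
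\end{proposition}

\begin{proof}
By (b) and (e), $\alpha_j(E_0-\beta)=1-4-6+9=0$ for $j\in J$.

We shall use the following \emph{repair} twice. Suppose that $F_l(p)\to0$ at a fixed simple zero $p\ne0$ of $y_l$. Multiply $h_l$ by $\exp\big(-2\chi\re(F_l(p)(z-p))\big)$, where $\chi$ is a fixed cutoff function equal to $1$ near $p$, supported away from $0$ and from the other zeros of $y_l$. This makes $F_l(p)=0$, and the factor tends to $1$ in $C^\infty$.

\emph{Step 1.} Apply Proposition \ref{starprop} in a variable $t$, with $s=4/3$, so that $\gamma_j=-2$ for $j\in J$. Use the coefficient $e^{|t|^2}$ at the node $i$ and $1$ at the other nodes. We obtain a tuple $Y(t)$, balanced for coefficients $\tilde h(t)$ such that $\log\tilde h_l$ is harmonic for $l\ne i$. Fix the parameter $r$, and put
\[
y_l(z)=z^{M_l}Y_l(z^3),\qquad h_l(z)=\tilde h_l(z^3).
\]
Only $y_i$ and the $y_j$ with $j\in J$ have nonzero zeros. At such a zero of $y_l$, the chain rule and \eqref{bethe} for $Y$ show that the expression $F_l$ for $(y,h,0)$ is
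\[
F_l=\frac1z\Big(-\sum_{l'}a_{ll'}M_{l'}-2-3\gamma_l\Big),
\]
where $\gamma_l$ is the source strength in the variable $t$. This vanishes by (b) and (c). It remains to split the zero at the origin.

\emph{Step 2.} For $j\in J'$, replace the factor $z^{M_j}$ by $z^{N_j}(z^3-\tau_j)$, with $\tau_j\neq0$ small. By (a) and (b), at the zeros of $z^3-\tau_j$ we have
\[
F_j=\frac1z\Big(-\sum_la_{jl}N_l-2\Big)+z^2\Psi_j(z^3)=\frac{\tau_j\Psi_j(\tau_j)}{|\tau_j|^{2/3}}\,\bar z .
\]
Here $z^2\Psi_j(z^3)=\p\log h_j-\sum_la_{jl}\,\p\log Y_l(z^3)$. The function $\Psi_j$ is holomorphic near $0$ and independent of the $\tau$'s.

By the open mapping theorem, or trivially if $\Psi_j\equiv0$, we can let $\tau_j\to0$ with $\tau_j\Psi_j(\tau_j)$ real. Multiply $h_j$ by $e^{K_j|z|^2}$, where
\[
K_j=-\tau_j\Psi_j(\tau_j)|\tau_j|^{-2/3}\to0 .
\]
Then $F_j=0$ at the new zeros. At the nonzero zeros of Step 1, the $F_l$ tend to $0$, and we repair them. Now fix the $\tau_j$, as small as we please.

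\emph{Step 3.} Whenever $N_l=2$, replace the factor $z^2$ of $y_l$ by $z^2-q^2$, with $q\ne0$ small. All zeros are now simple, and by (d) adjacent polynomials have no common zero.

Consider $F_l$ at the zeros $0$ and $\pm q$. By (d), the factors $z$ and $z^2-q^2$ contribute $0$ at the origin, and $1/z-1/z=0$ at $\pm q$. The remaining factors of the polynomials are nonvanishing functions of $z^3$ near $0$. Together with the coefficients they contribute $O(|z|^2)$, apart from a term $K_l\bar z$ when $l\in J'$. For such $l$, only the zero at the origin is in question, by (b).

Thus $F_l(0)=0$ if $N_l=1$, and $F_l(\pm q)=O(|q|^2)$ if $N_l=2$. In the second case write $F_l(\pm q)=b_0\pm b_1q$, so that $b_0,b_1=O(|q|)$. Multiply $h_l$ by $\exp\big(-2\re(b_0z+b_1z^2/2)\big)$. Then $F_l(\pm q)=0$. At all other zeros the $F_l$ tend to $0$ with $q$, and we repair them.

For each $r$ we have found a balanced tuple with degrees $\beta_l$. Its coefficients are arbitrarily close to $\tilde h(z^3)$ in $C^\infty$, and its zeros are $O(|r|^{1/3})$. As $r\to0$, the functions $\log\tilde h_l(z^3)$ stay bounded in $C^\infty(\overline B_1)$. This proves the proposition.
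\end{proof}

\appendix

\section{Lattice vectors in small rank}

\begin{proof}[Proof of Lemma \ref{lattice}]
For $B_2$, $B_3$ and $D_4$, in standard coordinates, $E_0$ is $(2,1)$, $(3,2,1)$ and $(3,2,1,0)$, and $\lambda$ has integer entries. The representations $5=4+1$, $14=9+4+1$ and $14=9+4+1+0$ by two, three and four squares are unique. So $\lambda$ is a signed permutation of $E_0$. For $D_4$ the zero entry lets us take the number of sign changes even.

For $C_3$ we have $2E_0=(5,3,1)$, and $2\lambda$ has odd entries. The only representation of $35$ by three odd squares is $25+9+1$.

For $G_2$, the lattice $Q^\vee$ is hexagonal, with norm form $x^2-xy+y^2$, and $E_0\in Q^\vee$ has norm $7$. There are $12=|W|$ vectors of norm $7$, so they form the orbit of $E_0$.

Consider $A_n$ with $n\le6$. Add the same constant to all entries of $E_0$ and $\lambda$, so that $E_0$ becomes $(3,2,\dots,3-n)$. If $n<6$, append $2-n,\dots,-3$ to both. Then $\lambda$ consists of seven integers whose first three power sums are $0,28,0$. We must show that they are $-3,\dots,3$.

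Let $d_l$ be the number of entries equal to $l$ minus the number equal to $-l$. Summing $(x^3-x)/6$ over the entries gives
\[
d_2+4d_3+10d_4+20d_5=0 .
\]
If an entry is $\pm5$, the others lie in $\{0,\pm1\}$, which contradicts this equation. If an entry is $\pm4$, the squares of the others sum to $12$. Then $|d_2+4d_3|\le4$, again a contradiction.

So $d_2=-4d_3$, and the first power sum gives $d_1=5d_3$. Since $|d_1|+|d_2|+|d_3|\le7$, all $d_l$ vanish. The entries are therefore $0,\pm x_1,\pm x_2,\pm x_3$ with $x_1^2+x_2^2+x_3^2=14$, that is, $0,\pm1,\pm2,\pm3$.
\end{proof}

\end{document}
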